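\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Jc}{\mathcal J}
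\newcommand{\Rc}{\mathcal R}
\newcommand{\Lin}{\mathscr L}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[KAM for the Klein Gordon equation on compact manifolds]{KAM for the Klein Gordon equation on compact manifolds of dimension two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In space dimension at least two, the KAM theorems available for wave equations concern tori, spheres and a few other manifolds whose spectrum has an arithmetic or a cluster structure. We prove a KAM theorem for the nonlinear Klein Gordon equation on an arbitrary compact Riemannian manifold of dimension two or three. The external parameters are the frequencies of the excited modes and a small random function of the Laplacian, which translates short spectral windows and splits no eigenvalue. For almost every such multiplier, most linear tori of any finite dimension persist, and they are reducible and linearly stable. The only information on the spectrum that we use is the Weyl law with its sharp remainder.
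\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

KAM theory for Hamiltonian PDEs began in one space dimension, with Kuksin \cite{K} and Wayne \cite{Way}. In higher dimension it has been developed mostly on the flat torus. There Bourgain \cite{B1,B2} constructed quasi-periodic solutions of Schr\"odinger and wave equations by a multiscale method (see also \cite{BB2,W}). Eliasson and Kuksin \cite{EK} obtained reducible, hence linearly stable, tori for the Schr\"odinger equation with a convolution potential, and the beam equation was treated in \cite{EGK}. Away from the torus, periodic solutions are known on Zoll manifolds \cite{BBP}, and periodic and quasi-periodic solutions of forced equations on compact Lie groups and homogeneous spaces \cite{BP,BCP}. Gr\'ebert and Paturel \cite{GP} proved a KAM theorem, with linear stability, for the Klein Gordon equation on $\mathbb S^d$ with a harmonic multiplier. Their paper is our starting point.

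In all these works the eigenvalues of the Laplacian are known explicitly, or up to a small error. For a general metric, the results that we know in the literature concern finite times, the strongest being the almost global existence theorem of Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}. Here we construct invariant tori in dimension two and three with no assumption on the metric.

\medskip

Let us first explain where the known methods stop. The operator obtained by linearizing the equation at a torus with frequency vector $\om\in\R^n$ acts on sequences $u(k)$, $k\in\Z^n$, of functions on the manifold. Its diagonal part has the eigenvalues $\lambda_a\pm\om\cdot k$, where the $\lambda_a$ are the linear frequencies. On the modes with $\lambda_a\sim N$ the perturbation has size $\eps/N$. On the sphere the $\lambda_a$ form clusters separated by gaps of size one, and the scheme of \cite{GP} is built on these gaps. On the torus one uses arithmetic, and the decay of the perturbation in the Fourier basis, to show that the small diagonal entries form groups which are far from one another.

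On a general manifold of dimension $d$ neither structure is available. The mean spacing of the frequencies is $N^{1-d}$. For $d=3$, a typical site $k$ may therefore carry about $\eps N$ diagonal entries which are smaller than the perturbation, and almost nothing is known about the matrix elements which couple them.

\medskip

We get around this by measuring the perturbation in the Hilbert--Schmidt norm. By the Weyl law, its restriction to a spectral interval of length one has Hilbert--Schmidt norm
\begin{equation}\label{heur}
O\big(\eps N^{-1}N^{(d-1)/2}\big)=O\big(\eps N^{(d-3)/2}\big),
\end{equation}
which stays small when $d\le3$. We translate short spectral windows by independent random amounts, of size $N^{(d-3)/2}$. A fractional moment estimate, of the kind used for Anderson localization, then shows that the Green function decays in $k$ on most boxes of size $N^\alpha$, even if every site is resonant. The probability that many boxes are exceptional is so small that the conclusion holds simultaneously for all Diophantine $\om$ and all small smooth potentials. It thus becomes a property of the linear frequencies alone, and it replaces the gaps and the arithmetic.

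The second ingredient is a multiscale analysis in which the Krein signature of approximate eigenvectors is propagated from one scale to the next. It gives both the inverse of the linearized operator and its reducibility.

\medskip

We now state the result. Let $\M$ be a smooth compact Riemannian manifold without boundary, of dimension $d\in\{2,3\}$. Let $m>0$ and $\Lambda_0=(-\Delta+m)^{1/2}$. Fix any real orthonormal basis $(\Psi_a)_{a\in\N}$ of $L^2(\M)$ with $\Lambda_0\Psi_a=\mu_a\Psi_a$. For $\rho=(\rho_j)_{j\ge0}\in[0,1]^\N$ we define the spectral multiplier
\begin{equation}\label{mult}
M_\rho=\sum_{j\ge0}\rho_j\,(1+j)^{\frac{d-3}3}\;\mathbf 1_{[j,j+1)}\big(\Lambda_0^{3/2}\big),
\end{equation}
and we give $[0,1]^\N$ the product of the Lebesgue measures. Near the frequency $N$ the windows in \eqref{mult} have length about $N^{-1/2}$. The operator $M_\rho$ is a function of the Laplacian of norm at most one. For $d=2$ it is compact, of order $-1/2$.

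Let $\A\subset\N$ be any set of $n\ge1$ modes and $\Lc=\N\setminus\A$. As in \cite{GP}, the frequencies $\xi=(\xi_a)_{a\in\A}$ of the excited modes are parameters. For $0<\delta\le1$ we consider
\begin{equation}\label{KG}
\partial_t^2u+\Lambda_{\rho,\xi}^2\,u+\eps g(x,u)=0,\qquad t\in\R,\ x\in\M,
\end{equation}
where
$$
\Lambda_{\rho,\xi}\Psi_a=\xi_a\Psi_a\ \text{ for }a\in\A,\qquad
\Lambda_{\rho,\xi}\Psi_a=(\Lambda_0+\delta M_\rho)\Psi_a\ \text{ for }a\in\Lc .
$$
The nonlinearity $g$ is smooth on the product of $\M$ with a complex neighbourhood of $\R$, holomorphic in $u$, and real for real $u$. Given actions $I\in(0,\infty)^n$, set
$$
u_0(\ph,x)=\sum_{a\in\A}\sqrt{2I_a/\xi_a}\,\cos\ph_a\,\Psi_a(x),\qquad\ph\in\T^n .
$$
Then $u_0(\ph+t\xi,x)$ solves \eqref{KG} for $\eps=0$. We call an invariant torus \emph{linearly stable} in $H^s\times H^{s-1}$ if every solution of the linearized equation in this space is, for $t\in\R$, the sum of a bounded term and of a vector tangent to the torus which grows at most linearly.

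\begin{theorem}\label{thmKG}
Fix $\M$, $m$ and $\delta$ as above. For almost every $\rho$ the following holds. Let $\A$, $I$ and $g$ be as above, let $\D\subset(0,\infty)^n$ be a compact cube, and let $s\ge1$ and $\varkappa>0$. There are $\eps_*>0$ and $C>0$ such that for $0<\eps<\eps_*$ there is a compact set
$$
\D'\subset\D,\qquad\meas(\D\setminus\D')\le\varkappa,
$$
with the following property. For each $\xi\in\D'$ there are a Diophantine vector $\om\in\R^n$ and a function $u\in C^\infty(\T^n,H^s(\M))$, with
$$
|\om-\xi|+\sup_{\ph\in\T^n}\|u(\ph,\cdot)-u_0(\ph,\cdot)\|_{H^s}\le C\eps,
$$
such that $u(\ph+t\om,x)$ solves \eqref{KG} for every $\ph$. In the directions normal to this torus, the linearized equation is reducible to a diagonal system with constant real frequencies. The torus is linearly stable in $H^s\times H^{s-1}$.
\end{theorem}

Reducibility is made precise in Theorem \ref{main}. If every mode is given a small parameter of its own, one obtains a single equation which has tori of all dimensions.

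\begin{corollary}\label{cor}
Let $g(x,u)=O(u^2)$ and $s\ge1$. For $\rho'\in[0,1]^\N$ put $M'_{\rho'}\Psi_a=(1+\mu_a)^{-1}\rho'_a\Psi_a$. For almost every $(\rho,\rho')$, the equation
$$
\partial_t^2u+(\Lambda_0+\delta M_\rho+\delta M'_{\rho'})^2u+g(x,u)=0
$$
has linearly stable invariant tori of every dimension $n\ge1$ in every neighbourhood of the origin of $H^s\times H^{s-1}$.
\end{corollary}

Theorem \ref{thmKG} applies for instance to hyperbolic manifolds, and to every metric on $\mathbb S^2$ or $\mathbb S^3$. It also applies to the flat tori $\T^2$ and $\T^3$, which are excluded in \cite[Remark 3.5]{GP} because the second Melnikov conditions fail. No condition is put on the set $\A$. The multiplier $M_\rho$ commutes with the isometries of $\M$, and within each window it preserves the multiplicities and the spacings of the eigenvalues.

This generality has a price. In \cite{GP} the $n$ parameters $\xi$ suffice, whereas we use infinitely many, and we prove nothing for a prescribed value such as $\rho=0$. Moreover our multiplier is added to $\Lambda_0$, not to $\Lambda_0^2$. Finally, \eqref{heur} shows that three is the critical dimension for the method, and we do not know whether the theorem holds for $d\ge4$ with a bounded multiplier.

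Several tools are borrowed. The fractional moment method is due to Aizenman and Molchanov \cite{AM}, and we use the weak $L^1$ estimate of \cite{AENSS}. The threshold \eqref{heur} is analogous to the one obtained in \cite{PSSS} for the Wegner orbital model, where whole Gaussian blocks are random. Random frequencies were used to construct quasi-periodic solutions of lattice equations by Bourgain and Wang \cite{BW}. Multiscale analysis and the elimination of double resonances go back to \cite{FS,FSW}. The Newton scheme uses counterterms in the manner of Moser and Herman, and the adapted frame of \cite{LGJV,BB1}.

We deduce Theorem \ref{thmKG} from an abstract KAM theorem, which is stated in Section \ref{s2}. Its separation hypothesis is verified in Section \ref{s3}, the only place where probability appears. Section \ref{s4} contains the multiscale analysis, and Section \ref{s5} the solution of the homological equation. The abstract theorem is proved in Section \ref{s6}.

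\section{Setting and abstract KAM theorem.}\label{s2}

\noindent{\bf Notations.}
We fix $\A$, identified with $\{1,\dots,n\}$, and the cube $\D$. For $k\in\Z^n$ we put $|k|=\max|k_i|$, and $Q_r=\{k:|k|\le r\}$. A \emph{box} is a product of $n$ finite intervals of $\Z$. We write $\partial_\om=\om\cdot\partial_\ph$, $\langle t\rangle=1+|t|$ and
$$
\D_\gamma=\{\om\in\D:\ |\om\cdot k|\ge\gamma|k|^{-n}\text{ for all }k\ne0\}.
$$
Then $\meas(\D\setminus\D_\gamma)\le C\gamma$. The Weyl law with sharp remainder \cite{H} gives
\begin{equation}\label{weyl}
\#\{a:\ N\le\mu_a\le N+1\}\le C\langle N\rangle^{d-1},\qquad N\ge0 .
\end{equation}

\smallskip
\noindent{\bf Linear space.}
We use the norm $(\sum\langle\mu_a\rangle^{2r}|u_a|^2)^{1/2}$ on $H^r$. Let $Z^r=H^r\times H^r$ and $J(p,q)=(q,-p)$. Let $Y^r\subset Z^r$ be the subspace carried by the modes $a\in\Lc$, and let $\iota$ be its inclusion in $Z^r$. Its orthogonal complement, of dimension $2n$, is called the tangential space. We keep the same letters for the complexified spaces. On $Y^0$ the operator
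$$
\Sigma=iJ
$$
is a self-adjoint involution. The normal frequencies $(\lambda_a)_{a\in\Lc}$ define a diagonal operator $\Lambda$ on $Y^0$, which acts in the same way on $p$ and $q$ and so commutes with $\Sigma$.

\smallskip
\noindent{\bf Functions on the torus.}
For a Banach space $X$ and $\s\ge0$, let $\Gc_\s(X)$ be the Gevrey space of the functions $f=\sum f_ke^{ik\cdot\ph}$ with
$$
\|f\|_{\s,X}=\sum_ke^{\s\sqrt{|k|}}\,\|f_k\|_X<\infty .
$$
Since $\sqrt{|k|}$ is subadditive, bounded bilinear maps act on these spaces with the same norm. Spaces of bounded operators are denoted by $\Bc$.

\smallskip
\noindent{\bf A class of potentials.}
For $s\ge2$ and $c>0$, let $\V(s,c)$ be the set of the families $V(\ph)$ of real symmetric operators on $Y^0$ of the form
$$
V(\ph)(p,q)=\iota^\top\big(v(\ph)p,\,0\big)+S(\ph)(p,q),\qquad
\|v\|_{2,H^s}+\|S\|_{2,\Bc(Y^{-s},Y^s)}\le c .
$$
Thus $V$ is a multiplication operator plus a smoothing one, and $\|V\|_{2,\Bc(Y^0)}\le Cc$. We always write
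$$
B=\Lambda^{-1/2}V\Lambda^{-1/2}.
$$

\smallskip
\noindent{\bf Infinite matrices.}
Given $\om$, $V$ and $\theta\in\C$, we define the Floquet operator
\begin{equation}\label{L}
(L(\theta)u)(k)=\big(\Lambda+(\theta+\om\cdot k)\Sigma\big)u(k)+\sum_{k'}B_{k-k'}u(k').
\end{equation}
The operator $L(0)$ is $J\partial_\om+\Lambda+B(\ph)$ written in Fourier variables. For a box $\Gamma$, let $L_\Gamma(\theta)$ be the compression of $L(\theta)$ to $\ell^2(\Gamma,Y^0)$, with domain $\ell^2(\Gamma,Y^1)$. Under Hypothesis A1 below it has compact resolvent, and for real $\theta$ it is self-adjoint and bounded below. A translation identifies $L_{k+\Gamma}(\theta)$ with $L_\Gamma(\theta+\om\cdot k)$.

For a matrix $A=(A(k,k'))$ with entries in $\Bc(Y^0)$ we put
$$
|A|_\s=\sum_{l\in\Z^n}e^{\s\sqrt{|l|}}\sup_{k-k'=l}\|A(k,k')\| .
$$
This norm is submultiplicative and dominates the operator norm.

\subsection{Hypotheses on the spectrum of $\Lambda$}\

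\smallskip
\noindent{\bf Hypothesis A1 -- Asymptotics.} For all $a\in\Lc$ we have $\mu_a\le\lambda_a\le\mu_a+2$.

\smallskip
The next hypothesis involves an exponent $\alpha$. Given $\om$ and $V$, we say that $\theta\in\C$ is \emph{$N$-good} if
$$
|L_\Gamma(\theta)^{-1}|_1\le N^3\quad\text{for every box }\Gamma\subset Q_{N^\alpha},
$$
and \emph{$N$-bad} otherwise. When $\theta$ is fixed, a site $k$ is called $N$-good or $N$-bad if $\theta+\om\cdot k$ is.

\smallskip
\noindent{\bf Hypothesis A2 -- Separation.} There are $0<\alpha\le1/400$, $s_*\ge2$ and $c_*>0$, and for each $\gamma>0$ a number $N_0(\gamma)$, with the following property. Let $N\ge N_0(\gamma)$ be an integer, and let
\begin{equation}\label{param}
\om\in\D_\gamma,\qquad V\in\V(s_*,c_*),\qquad N\le|\Re\theta|\le2N .
\end{equation}
Then every sequence $0=k_0,k_1,k_2,\dots$ of $N$-bad sites with $|k_{i+1}-k_i|\le N^\alpha$ stays in $Q_{N^{4\alpha}}$.

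\subsection{The abstract KAM theorem}
For $\om\in\D$, let $\Lambda_\om$ be the diagonal operator with eigenvalues $\om_a$ for $a\in\A$ and $\lambda_a$ for $a\in\Lc$. Let $\partial_uG=g$. For $\beta\in\R^n$ and $z=(p,q)$ consider the Hamiltonian
$$
H(z)=\frac12\langle\Lambda_\om z,z\rangle+\frac12\sum_{a\in\A}\beta_ap_a^2+\eps\int_\M G\big(x,\Lambda_\om^{-1/2}p\big)\,dx .
$$
A map $K:\T^n\to Z^{s+1}$ gives solutions $K(\ph+t\om)$ of $\dot z=J\nabla H(z)$ if and only if
$$
\Fc(K,\beta):=J\partial_\om K+\nabla H(K)=0 .
$$
For $\eps=0$ and $\beta=0$ a solution is
$$
K_0(\ph)=\sum_{a\in\A}\sqrt{2I_a}\,(\cos\ph_a,-\sin\ph_a)\Psi_a .
$$
By the Lipschitz norm of a function of $\om$ we mean the sum of its supremum and its Lipschitz constant.

\begin{theorem}\label{main}
Assume A1 and A2. Let $s\ge\max(s_*,n+8)$ be an integer and let $\varkappa>0$. There are $\eps_*>0$ and $C>0$ such that for $0<\eps<\eps_*$ there is a compact set $\Oc\subset\D$ of Diophantine vectors, with $\meas(\D\setminus\Oc)\le\varkappa$, on which the following holds.
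\begin{itemize}
\item[(i)] There are real maps $K:\Oc\to\Gc_3(Z^{s+1})$ and $\beta:\Oc\to\R^n$ with $\Fc(K,\beta)=0$. The Lipschitz norms of $K-K_0$ and $\beta$ are at most $C\eps$.
\item[(ii)] For each $\om\in\Oc$ there are real numbers $\Omega_b$ and linear maps
$$
\Phi(\ph):\C^n\times\C^n\times\ell^2_r\to Z^r,\qquad\ell^2_r=\Big\{c:\sum_b\langle\Omega_b\rangle^{2r}|c_b|^2<\infty\Big\}.
$$
For $|r|\le s-1$ these maps are isomorphisms, bounded together with their inverses uniformly in $\ph$. The substitution $\Phi(\ph+t\om)(x,y,c)$ transforms the equation linearized at $K(\ph+t\om)$ into
$$
\dot y=0,\qquad\dot c_b=i\Omega_bc_b,\qquad\dot x=A(\ph+t\om)(y,c),
$$
where the linear maps $A(\ph):\C^n\times\ell^2_r\to\C^n$ are uniformly bounded.
\end{itemize}
\end{theorem}

The variable $x$ describes the tangent space of the torus. Hence (ii) implies linear stability, and shows that the normal component of any linearized solution is almost periodic.

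\section{Application to Klein Gordon on $\M$.}\label{s3}

In this section $\Lambda$ is the restriction of $\Lambda_0+\delta M'_{\rho'}+\delta M_\rho$ to the modes of $\Lc$, where $\rho'\in[0,1]^\N$ is fixed. Theorem \ref{thmKG} corresponds to $\rho'=0$. Hypothesis A1 is clear.

\begin{proposition}\label{A2OK}
For almost every $\rho$, Hypothesis A2 holds with $\alpha=1/(400n)$.
\end{proposition}

In the proof, the constants $C$ depend only on $\M$, $m$, $\delta$ and $n$. We fix $\gamma$, and take $N$ large in terms of all the data. We put
$$
\ell=N^\alpha,\qquad R=N^{4\alpha},\qquad h=N^{-1/2},\qquad w=N^{(d-3)/2},\qquad\nu=\lceil w/h\rceil .
$$
Note that $h\le w\le1$. Until Section \ref{unif} we fix a triple $(\theta,\om,V)$ as in \eqref{param}, which does not depend on $\rho$.

If $|\Im\theta|\ge1$, a Neumann series shows that all the sites are $N$-good when $c_*$ is small. So we assume $|\Im\theta|\le1$. We also assume $\Re\theta>0$. The other case is the same after changing the signs of $\theta$, $\om$ and $\Sigma$. Write $\theta+\om\cdot k=\tau_k+iy$. Since $R^n=N^{1/100}$ and $\om\in\D_\gamma$, for distinct $k,k'\in Q_{2R}$ we have
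\begin{equation}\label{tau}
N/2\le\tau_k\le3N,\qquad|\tau_k-\tau_{k'}|\ge2N^{-1/20}.
\end{equation}

\subsection{Coarse and fine variables}
Let $\Pi_j$ be the projector of $Y^0$ onto the \emph{window} $j$, that is, onto the modes $a\in\Lc$ with $j\le\mu_a^{3/2}<j+1$. Let $m_j$ be its rank. The multiplier translates this window by $t_j=\delta(1+j)^{(d-3)/3}\rho_j$.

Let $\Jc=\{j:N/4\le j^{2/3}\le4N\}$. For $j\in\Jc$, the variable $t_j$ is uniform on an interval whose length lies between $\delta w/3$ and $2w$. Cut this interval into $\nu$ equal parts and write
$$
t_j=c_j+f_j,
$$
where $c_j$ is the left end of the part which contains $t_j$. All the variables $c_j$ and $f_j$ are independent, and $f_j$ is uniform on an interval whose length lies between $\delta h/6$ and $2h$. The eigenvalues of $\Lambda$ in the window $j$ belong to $j^{2/3}+c_j+[0,4h]$.

We say that $j\in\Jc$ is \emph{attached} to the site $k\in Q_{2R}$ if
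$$
|j^{2/3}+c_j-\tau_k|\le5h .
$$
Let $\chi_{j,k}$ be the indicator of this event, which depends only on $c_j$. If $j$ is attached to $k$, its eigenvalues are within $9h$ of $\tau_k$. The eigenvalues of all the windows not attached to $k$ are at distance at least $h$ from $\tau_k$. By \eqref{tau}, a window is attached to at most one site.

We have $\chi_{j,k}=0$ unless $j$ belongs to $\Jc_k=\{j\in\Jc:|j^{2/3}-\tau_k|\le7w\}$. From the definitions and from \eqref{weyl},
\begin{equation}\label{count}
\EE\chi_{j,k}\le\frac C\nu,\qquad\#\Jc_k\le C\nu,\qquad\sum_{j\in\Jc_k}m_j\le CN\nu^2\le CN^2 .
\end{equation}

\subsection{Reduction to the attached windows}
Let $\Gamma\subset Q_{2R}$ be a box. Call \emph{vertex} a pair $x=(j,k)$ with $j\in\Jc_k$, and put $m_x=m_j$ and $\chi_x=\chi_{j,k}$. The vertex is \emph{active} if $\chi_x=1$. Let $P_x$ be the projector $\frac12(1-\Sigma)\Pi_j$ acting at the site $k$. Let $P$ be the sum of the $P_x$ over the active vertices with $k\in\Gamma$. For $x=(j,k)$ and $x'=(j',k')$ we define the deterministic numbers
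$$
b(x,x')=N^{-1/2}\|\Pi_jV_{k-k'}\Pi_{j'}\|_{\HS}+c_*e^{-2\sqrt{|k-k'|}} .
$$
Since $\sum_{j'}\|\Pi_jV_l\Pi_{j'}\|_{\HS}^2\le m_j\|V_l\|^2$, the bounds \eqref{count} give
\begin{equation}\label{b2}
\sum_{j\in\Jc_k,\ j'\in\Jc_{k'}}b(x,x')^2\le Cc_*^2\,\nu^2e^{-4\sqrt{|k-k'|}} .
\end{equation}
This is the precise form of \eqref{heur}.

\begin{lemma}\label{schur}
There is a matrix $\widetilde L_\Gamma=A_\Gamma+\sum_xf_jP_x$ on the range of $P$, where the sum is over the active vertices $x=(j,k)$ with $k\in\Gamma$, such that:
\begin{itemize}
\item[(i)] $A_\Gamma$ does not depend on the variables $f_j$ of the windows attached to sites of $Q_{2R}$, and $\Im A_\Gamma$ is semidefinite;
\item[(ii)] $\|P_xA_\Gamma P_{x'}\|_{\HS}\le Ch\,b(x,x')$ for $x\ne x'$;
\item[(iii)] if $|\widetilde L_\Gamma^{-1}|_1\le N^{2.2}$, then $|L_\Gamma(\theta)^{-1}|_1\le CN^{2.2}$.
\end{itemize}
\end{lemma}

\begin{proof}
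All the matrices are restricted to $\Gamma$. Let $X$ be the diagonal operator equal to $\Lambda+(\tau_k+iy)\Sigma$ at the site $k$, so that $L_\Gamma=\Lambda^{-1/2}(\Lambda X+V)\Lambda^{-1/2}$. Put $P'=1-P$, and let $D$ be the inverse of $\Lambda X$ on the range of $P'$, extended by zero. The nonzero entries of $D$ are
$$
\frac1{\lambda_a\big(\lambda_a\pm(\tau_k+iy)\big)},\qquad\text{where }|\lambda_a\pm\tau_k|\ge h .
$$
Distinguishing the cases $\lambda_a\ge N/4$ and $\lambda_a<N/4$, we get
$$
\|D\|\le Ch,\qquad\|\Lambda^{1/2}D\|\le C,\qquad\|\Lambda D\|\le1/h .
$$
Hence $T=V(1+DV)^{-1}$ is given by a Neumann series, and $|T-V|_2\le Cc_*^2h$.

The operator $P'L_\Gamma P'$ is invertible on the range of $P'$, with inverse $G'=\Lambda^{1/2}(D-DTD)\Lambda^{1/2}$, and $|G'|_1\le C/h$. The Schur complement on the range of $P$ is
$$
L^\sharp=PXP+P\Lambda^{-1/2}T\Lambda^{-1/2}P .
$$
When it is invertible, $L_\Gamma^{-1}=G'+(P-G'BP)(L^\sharp)^{-1}(P-PBG')$. Since $|BP|_1+|PB|_1\le Ch$, we obtain
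\begin{equation}\label{sch}
|L_\Gamma^{-1}|_1\le C/h+C\,|(L^\sharp)^{-1}|_1 .
\end{equation}

We now remove the dependence of $T$ on the fine variables. Let $\widetilde D$ be obtained from $D$ by setting $f_j=0$ for all the attached windows, and $y=0$ in the entries with the sign $+$. An entry with the sign $+$ changes by $O(N^{-2})$. An entry with the sign $-$ at the site $k$ changes only if its window is attached to another site. In that case $|\lambda_a-\tau_k|\ge N^{-1/20}$ by \eqref{tau}, so the change is $O(hN^{-1+1/10})=O(N^{-1.4})$. Put
$$
\widetilde T=V(1+\widetilde DV)^{-1},\qquad\widetilde L_\Gamma=PXP+P\tau^{-1/2}\widetilde T\tau^{-1/2}P,
$$
where $\tau$ is the multiplication by $\tau_k$. We have $|T-\widetilde T|_1\le CN^{-1.4}$ and $\|(\Lambda^{-1/2}-\tau^{-1/2})P\|\le CN^{-2}$. Therefore $|L^\sharp-\widetilde L_\Gamma|_1\le CN^{-2.4}$. A Neumann series and \eqref{sch} give (iii).

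The fine variables of the attached windows enter $\widetilde L_\Gamma$ only through $PXP$, as stated. The entries of $\Im\widetilde D$ vanish or have the sign of $y$. Moreover
$$
\Im\widetilde T=-\widetilde T^*(\Im\widetilde D)\widetilde T,\qquad\Im(PXP)=-yP .
$$
This proves (i). Finally $|\widetilde T-V|_2\le Cc_*^2h$, so for $x\ne x'$
$$
\|P_xA_\Gamma P_{x'}\|_{\HS}\le\frac CN\Big(\|\Pi_jV_{k-k'}\Pi_{j'}\|_{\HS}+\sqrt{m_j}\,c_*^2\,h\,e^{-2\sqrt{|k-k'|}}\Big).
$$
Since $1/N=hN^{-1/2}$ and $\sqrt{m_j}\le CN$, this is (ii).
\end{proof}

\subsection{Fractional moments}
We use the weak $L^1$ estimate of \cite[Section 1.3 and Appendix C]{AENSS}, which its authors derive from work of Naboko. For matrices it reads as follows. There is an absolute constant $C$ such that, if $\Im A$ is semidefinite, then for all matrices $W$, $W'$ and all $t>0$
$$
\meas\{f\in\R:\ \|W(A+f)^{-1}W'\|_{\HS}>t\}\le\frac Ct\,\|W\|_{\HS}\|W'\|_{\HS} .
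$$
The density of $f_j$ is at most $C/h$. Integrating in $t$ we deduce, for fixed $A$, $W$ and $W'$,
\begin{equation}\label{weak}
\EE\,\|W(A+f_j)^{-1}W'\|_{\HS}^{1/2}\le C_0\Big(\frac{\|W\|_{\HS}\|W'\|_{\HS}}h\Big)^{1/2}.
\end{equation}

Let $\EE_f$ be the expectation over the fine variables of the attached windows, all the other variables being fixed. A \emph{path} is a sequence of vertices $x_i=(j_i,k_i)$, $0\le i\le r$, in which the windows $j_i$ are distinct. The length $r=0$ is allowed. For $k\in Q_R$ we put
$$
\Theta_k=h^{-1/2}\sum(m_{x_0}m_{x_r})^{1/4}\prod_{i=0}^r\chi_{x_i}\prod_{i=1}^rC_1\,e^{\frac12\sqrt{|k_i-k_{i-1}|}}\,b(x_{i-1},x_i)^{1/2},
$$
where the sum is over all the paths whose sites lie in $k+Q_\ell$.

\begin{lemma}\label{fm}
For a suitable constant $C_1$ and for $c_*$ small enough, we have
$$
\EE_f\,|\widetilde L_\Gamma^{-1}|_1^{1/2}\le C\,\Theta_k\quad\text{for every box }\Gamma\subset k+Q_\ell,\qquad\text{and}\qquad\EE\,\Theta_k\le C\ell^nN .
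$$
\end{lemma}

\begin{proof}
Let $\mathcal X$ be a set of active vertices with sites in $\Gamma$, and let $\mathsf G_{\mathcal X}$ be the inverse of the compression of $\widetilde L_\Gamma$ to these vertices. It exists almost surely, because the determinant is a nonzero polynomial in the $f_j$. We claim that for $x,x'\in\mathcal X$ and every fixed matrix $W$,
\begin{equation}\label{saw}
\EE_f\|W\mathsf G_{\mathcal X}(x,x')\|_{\HS}^{1/2}\le C_0\Big(\frac{\|W\|_{\HS}\sqrt{m_{x'}}}h\Big)^{1/2}\sum\prod_{i=1}^rC_1\,b(x_{i-1},x_i)^{1/2},
\end{equation}
where the sum is over the paths from $x$ to $x'$ in $\mathcal X$.

Write $x=(j,k)$. Distinct active vertices have distinct windows. So by the Schur formula $\mathsf G_{\mathcal X}(x,x)=(A+f_j)^{-1}$, where $A$ does not depend on $f_j$ and $\Im A$ is semidefinite. For $x=x'$ the claim follows from \eqref{weak}. For $x\ne x'$ we have
$$
\mathsf G_{\mathcal X}(x,x')=-\mathsf G_{\mathcal X}(x,x)\sum_{x_1\in\mathcal X\setminus\{x\}}P_xA_\Gamma P_{x_1}\,\mathsf G_{\mathcal X\setminus\{x\}}(x_1,x'),
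$$
and the last sum does not depend on $f_j$. We integrate first in $f_j$, using \eqref{weak}. The left side of \eqref{saw} is then at most
$$
C_0\Big(\frac{\|W\|_{\HS}}h\Big)^{1/2}\sum_{x_1}\EE_f\big\|P_xA_\Gamma P_{x_1}\mathsf G_{\mathcal X\setminus\{x\}}(x_1,x')\big\|_{\HS}^{1/2}.
$$
The claim follows by induction on $\#\mathcal X$, thanks to Lemma \ref{schur}(ii). We now take $W=P_x$, multiply by $e^{\frac12\sqrt{|k-k'|}}$ and sum over $x$ and $x'=(j',k')$. Since the square root is subadditive, this gives the first assertion.

The windows along a path are distinct, so $\EE\prod\chi_{x_i}\le(C/\nu)^{r+1}$. Hence
$$
\EE\,\Theta_k\le Ch^{-1/2}\sum_{r\ge0}\langle\mathsf v,\mathsf M^r\mathsf v\rangle,
$$
where the vector $\mathsf v$ and the matrix $\mathsf M$ are indexed by the vertices with sites in $k+Q_\ell$, and
$$
\mathsf v_x=\frac{m_x^{1/4}}{\nu^{1/2}},\qquad\mathsf M(x_0,x_1)=\frac C\nu\,e^{\frac12\sqrt{|k_0-k_1|}}\,b(x_0,x_1)^{1/2}.
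$$
By \eqref{count}, \eqref{b2} and the Cauchy--Schwarz inequality, the block of $\mathsf M$ between two sites $k_0$ and $k_1$ has squared Hilbert--Schmidt norm at most $Cc_*e^{-\sqrt{|k_0-k_1|}}$. Thus $\|\mathsf M\|\le C\sqrt{c_*}$, and we fix $c_*$ so that this is at most $1/2$. In the same way, $\|\mathsf v\|^2\le C\ell^n(N\nu)^{1/2}\le C\ell^nN^{3/4}$. Since $h^{-1/2}=N^{1/4}$, the second assertion follows.
\end{proof}

Call $k\in Q_R$ \emph{defective} if the bound $|\widetilde L_\Gamma^{-1}|_1\le N^{2.2}$ fails for some box $\Gamma\subset k+Q_\ell$.

\begin{lemma}\label{ldp}
Let $p=\lceil N^{2\alpha}\rceil$. With probability at least $1-e^{-p}$, the defective sites are covered by fewer than $p$ translates of $Q_{2\ell}$.
\end{lemma}

\begin{proof}
If they are not, there are $p$ defective sites $k^1,\dots,k^p$ at mutual distances greater than $2\ell$. Fix $p$ sites at such distances. The cubes $k^i+Q_\ell$ are disjoint. By Lemma \ref{schur}(i), the events ``$k^i$ is defective'' are then independent for $\EE_f$. By Lemma \ref{fm} and the Markov inequality, each of them has conditional probability at most $C\ell^{2n}N^{-1.1}\Theta_{k^i}$.

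Next we show that $\EE\prod_i\Theta_{k^i}\le\prod_i\EE\,\Theta_{k^i}$. Expand the product as a sum over $p$ paths. If two of the paths share a window, the term vanishes, because a window is attached to at most one site. Otherwise the $p$ factors are independent.

Summing over the choices of the sites, we bound the probability by
$$
\big(CR^n\ell^{3n}N^{-0.1}\big)^p=\big(CN^{7/400-1/10}\big)^p\le e^{-p}.\qedhere
$$
\end{proof}

\subsection{Uniformity and conclusion}\label{unif}

\begin{proof}[Proof of Proposition \ref{A2OK}]
Choose $s_*>2$ with $30/(s_*-2)<\alpha$. Consider the set of the triples \eqref{param} with $|\Im\theta|\le1$. It does not depend on $\rho$. We give it the distance
$$
|\theta-\theta'|+|\om-\om'|+\|V-V'\|_{1,\Bc(Y^0)} .
$$
Discard in $v$ and $S$ the Fourier modes $|k|>(5\log N)^2$ and the spatial modes $\mu_a>N^{5/(s_*-2)}$. Since $H^2\subset L^\infty$, this changes $V$ by $O(N^{-5})$. What remains lies in a bounded subset of a normed space of dimension at most $C(\log N)^{2n}N^{30/(s_*-2)}$. So our set of triples contains an $N^{-4}$-net with at most $\exp(N^\alpha)$ points.

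By Lemma \ref{ldp} and the Borel--Cantelli lemma, for almost every $\rho$ and all large $N$, the conclusion of that lemma holds at every point of the net.

Now take an arbitrary triple and a nearest point of the net. For $\Gamma\subset Q_{2R}$, the two operators $L_\Gamma$ differ by at most $N^{-3}$ in the norm $|\cdot|_1$. By Lemma \ref{schur}(iii), a site of $Q_R$ which is not defective for the point of the net is $N$-good for the given triple. Hence the $N$-bad sites of $Q_R$ are covered by fewer than $p$ translates of $Q_{2\ell}$.

Suppose that a sequence as in A2 leaves $Q_R$. The numbers $|k_i|\le R$ are then $\ell$-dense in $[0,R]$, and they lie in $p$ intervals of length $4\ell$. This forces $R\le6p\ell$, which is false for large $N$. We conclude by letting $\gamma$ tend to zero along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKG}]
There are countably many sets $\A$, and every cube is contained in one of the cubes $[1/i,i]^n$. So for almost every $\rho$, A2 holds for all $\A$ and $\D$. We apply Theorem \ref{main} with $\varkappa/2$ and with an integer regularity larger than $s+1$. If $K=(p,q)$, then $u=\Lambda_\om^{-1/2}p$ gives a solution of \eqref{KG} with
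$$
\xi_a=\sqrt{\om_a^2+\om_a\beta_a(\om)} .
$$
The map $\om\mapsto\xi-\om$ has Lipschitz norm $O(\eps)$ on $\Oc$. Hence $\om\mapsto\xi$ is injective, its image has measure at least $\meas\Oc-C\eps$, and this image lies within $C\eps$ of $\D$. We take for $\D'$ its intersection with $\D$. The space $Z^r$ corresponds to $(u,\partial_tu)\in H^{r+1/2}\times H^{r-1/2}$, so reducibility and stability follow from Theorem \ref{main}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix a neighbourhood of the origin, a set $\A$ of $n$ modes, the numbers $(\rho'_a)_{a\in\Lc}$, and a value of $\rho$ for which A2 holds. The map $(\rho'_a)_{a\in\A}\mapsto\xi$ is affine and invertible. The scaling $u\to\eps u$ produces the nonlinearity $\eps g_\eps$, where $g_\eps(x,u)=\eps^{-2}g(x,\eps u)$. The proof of Theorem \ref{main} uses only upper bounds on the nonlinearity, and these are uniform in $\eps$.

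So the argument above provides a linearly stable torus in the given neighbourhood, for all $(\rho'_a)_{a\in\A}$ outside a set of measure $O(\varkappa)$. As $\varkappa$ is arbitrary, this exceptional set is null. The set of the pairs $(\rho,\rho')$ for which such a torus exists is the projection of a Borel set, hence is measurable. We conclude by the Fubini theorem and a countable intersection.
\end{proof}

\begin{remark}
Apart from the product rules in Sobolev spaces, the proof for $d=3$ uses only that an interval $[N,N+1]$ contains $O(N^2)$ frequencies. For $\Lambda_0=(\Delta^2+m)^{1/2}$ the Weyl law gives this bound up to dimension five. So Theorem \ref{thmKG} also holds for the beam equation in dimensions three to five, with the multiplier \eqref{mult} written for $d=3$ and with $H^r$ replaced by the domain of $\Lambda_0^r$.
\end{remark}

\section{Singular sites and Krein signature.}\label{s4}

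From now on we assume A1 and A2, and we fix $s$ as in Theorem \ref{main} and $\gamma>0$. We put $\V=\V(s,c_*)$. We decrease $c_*$ so that $\|B\|_{2,\Bc(Y^r)}\le1$ for $V\in\V$ and $|r|\le s$. Throughout, $\om\in\D_\gamma$ and $V\in\V$.

Sequences defined on a box are extended by zero. We write $|u(k)|$ for the norm in $Y^0$ and $\|u\|$ for the norm in $\ell^2$. The Krein form is
$$
[u,v]=\langle\Sigma u,v\rangle .
$$
For $j\ge0$ we set
\begin{gather*}
\ell_{j+1}=\ell_j^3,\qquad R_j=\ell_j^{9/8},\qquad T_j=\ell_j^4,\qquad\ka_j=\frac14+\frac1{4(j+1)},\\
\eta_j=\exp(-\ell_j^{\alpha/4}),\qquad\vartheta_j=\eta_j^{1/(10n+10)} .
\end{gather*}
The first scale $\ell_0\ge N_0(\gamma)$ is large, independently of $\om$ and $V$. The inequalities between these parameters which we use hold for all $j$ once $\ell_0$ is large enough. Note that $R_{j+1}=\ell_j^{27/8}$ is much smaller than $T_j$. In this section the constants $C$ do not depend on $\ell_0$.

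\subsection{A maximum principle}

\begin{definition}
A number $\theta\in\C$ is \emph{$(\ka,\ell,\eta)$-singular} if there are a box $\Gamma\ni0$ and $u\in\ell^2(\Gamma,Y^1)$ such that
$$
|u(0)|=1,\qquad|u(k)|\le e^{\ka\sqrt{|k|}}\ \text{ for all }k,\qquad|(L_\Gamma(\theta)u)(k)|\le\eta\ \text{ for }|k|\le\ell .
$$
It is \emph{$j$-singular} if it is $(\ka_j,\ell_j,\eta_j)$-singular. When $\theta$ is fixed, a site $k$ is singular if $\theta+\om\cdot k$ is.
\end{definition}

The set of singular numbers shrinks when $\ka$ or $\eta$ decreases and when $\ell$ increases.

\begin{lemma}\label{mp}
{\rm(i)} Let $\Gamma$ be a box, $u\in\ell^2(\Gamma,Y^1)$, $f=L_\Gamma(\theta)u$ and $k_0\in\Gamma$. There is a site $k\in\Gamma$ such that
$$
|u(k_0)|\le e^{-\ka\sqrt{|k-k_0|}}\,|u(k)|,
$$
and such that either $k$ is $(\ka,\ell,\eta)$-singular or $|u(k)|\le\eta^{-1}\max_{k+Q_\ell}|f|$.

{\rm(ii)} For $N$ large, an $N$-good number is not $(\frac12,N^\alpha,N^{-4})$-singular.
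\end{lemma}

\begin{proof}
(i) Let $k$ maximize $e^{-\ka\sqrt{|k-k_0|}}|u(k)|$. Then $|u(k')|\le e^{\ka\sqrt{|k'-k|}}|u(k)|$ for all $k'$. If the second alternative fails, the sequence $u(k+\cdot)/|u(k)|$ shows that $k$ is singular.

(ii) Suppose that $\Gamma$ and $u$ are as in the definition, and let $\Gamma'=\Gamma\cap Q_{N^\alpha}$. On $\Gamma'$ we have $u=L_{\Gamma'}^{-1}(L_\Gamma u-B\mathbf 1_{\Gamma\setminus\Gamma'}u)$. Therefore $|u(0)|\le N^{-1}+N^3\exp(-\frac12N^{\alpha/2})<1$, a contradiction.
\end{proof}

\subsection{Non-resonance conditions}
For $1\le t\le2$, let $\Rc_j(t)$ be the set of the real $\theta$ such that, for some box $\Gamma\subset Q_{\ell_j}$, the operator $L_\Gamma(\theta)$ has an eigenvalue of modulus less than $t\sqrt{\eta_j}$. We consider the following conditions on the pair $(\om,V)$.

\smallskip
\noindent{\bf Initial condition.} We have $\|B\|_{2,\Bc(Y^0)}\le\eta_0$, and for $|k|\le\ell_0^2$ and $a,b\in\Lc$,
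\begin{equation}\label{init}
|\om\cdot k+\lambda_a|\ge\sqrt{\vartheta_0},\qquad|\om\cdot k+\lambda_a+\lambda_b|\ge\sqrt{\vartheta_0}.
\end{equation}

\noindent{\bf Condition $\mathrm M_j(t)$.} If $\theta\in\Rc_j(t)\cup\{0\}$, $|\theta|\le T_j$ and $R_j\le|k|\le T_j$, then $\theta+\om\cdot k\notin\Rc_j(t)$.

\smallskip
The condition $\mathrm M_j(t)$ gets stronger as $t$ increases. We say that $(\om,V)$ is \emph{non-resonant} if it satisfies the initial condition and $\mathrm M_j(1)$ for all $j\ge0$.

\begin{proposition}\label{msa}
Assume the initial condition, and $\mathrm M_i(1)$ for $0\le i<j$. Then:
\begin{itemize}
\item[$(a_j)$] If $\theta\in\C$, $\Gamma\subset Q_{2R_j}$ is a box and $\|L_\Gamma(\theta)u\|\le\vartheta_j\|u\|$, then
$$
|[u,u]|\ge\big(\tfrac12+2^{-j-2}\big)\|u\|^2 .
$$
\item[$(b_j)$] If $\theta\in\C$ is $j$-singular and $|\Re\theta|\le T_j$, then $\Re\theta\in\Rc_j(1)$.
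\end{itemize}
If $\mathrm M_j(1)$ holds as well, then:
\begin{itemize}
\item[$(c_j)$] If $|\Re\theta|\le T_j/2$, any two $j$-singular sites of $Q_{3R_{j+1}}$ are at distance less than $R_j$.
\end{itemize}
\end{proposition}

\begin{proof}
Assertion $(c_j)$ follows directly from $(b_j)$ and $\mathrm M_j(1)$. Once $(a_j)$ is known, $(b_j)$ follows if we find a box $\Gamma\subset Q_{\ell_j}$ and $\psi\ne0$ with
\begin{equation}\label{quasi}
\|L_\Gamma(\theta)\psi\|\le\eta_j^{2/3}\|\psi\| .
\end{equation}
Indeed $\Im\langle L_\Gamma(\theta)\psi,\psi\rangle=\Im\theta\,[\psi,\psi]$, so $|\Im\theta|\le2\eta_j^{2/3}$. Hence $\|L_\Gamma(\Re\theta)\psi\|\le3\eta_j^{2/3}\|\psi\|$, and $\Re\theta\in\Rc_j(1)$. We argue by induction on $j$.

\smallskip
\emph{The first scale.} Let $\|u\|=1$ and $\|L_\Gamma(\theta)u\|\le\vartheta_0$. The diagonal part $X$ of $L_\Gamma(\theta)$, which has the entries $\lambda_a\pm(\theta+\om\cdot k)$, satisfies $\|Xu\|\le2\vartheta_0$. The sum of two entries with opposite signs has modulus at least $\sqrt{\vartheta_0}$, by \eqref{init}. So all the entries of modulus less than $\sqrt{\vartheta_0}/2$ have the same sign. The part of $u$ carried by the other entries has norm at most $4\sqrt{\vartheta_0}$. This gives $(a_0)$.

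If $u$ shows that $\theta$ is $0$-singular, then
\begin{equation}\label{sing0}
|(\Lambda+\theta\Sigma)u(0)|\le2\eta_0 .
\end{equation}
This gives \eqref{quasi} with the box $\{0\}$.

\smallskip
\emph{Proof of $(a_{j+1})$.} Let $\|u\|=1$. If $|\Re\theta|\ge T_j/2$, then on one of the two eigenspaces of $\Sigma$ all the entries of $X$ have modulus at least $T_j/4$. The component of $u$ in that eigenspace is $O(1/T_j)$, and we are done.

Otherwise, by $(c_j)$, there is $k_1\in\Gamma$ such that all the $j$-singular sites of $\Gamma$ lie in $k_1+Q_{R_j}$. Let $u'$ be the restriction of $u$ to $\Gamma'=\Gamma\cap(k_1+Q_{2R_j})$. By Lemma \ref{mp}(i), outside $\Gamma'$ we have
$$
|u(k)|\le\max\big(\vartheta_{j+1}/\eta_j,\ e^{-\sqrt{R_j}/4}\big).
$$
Hence $\|u-u'\|\le\vartheta_j^2$ and $\|L_{\Gamma'}(\theta)u'\|\le\vartheta_j\|u'\|$. After a translation we may apply $(a_j)$ to $u'$. We get $|[u,u]|\ge\frac12+2^{-j-2}-2\vartheta_j^4$, which suffices.

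\smallskip
\emph{Proof of $(b_{j+1})$.} Write $\ell=\ell_{j+1}$. Let $\Gamma$ and $u$ show that $\theta$ is $(j+1)$-singular. We first find a set $\mathcal S\subset Q_\ell$ such that:
\begin{itemize}
\item[(S1)] no site of $Q_\ell\setminus\mathcal S$ is $(\ka_j,\ell/2,\eta_j)$-singular;
\item[(S2)] every sequence in $\mathcal S$ with steps at most $\ell^\alpha$ has diameter at most $\ell^{3/8}$.
\end{itemize}
If $|\Re\theta|\le T_j/2$, we take the $j$-singular sites of $Q_\ell$, and we use $(c_j)$ and $R_j=\ell^{3/8}$. Otherwise let $N$ be the integer part of $\frac34|\Re\theta|$. Then $\ell\le N\le\ell^4$, and $N\le|\Re\theta+\om\cdot k|\le2N$ on $Q_\ell$. In this case we take the $N$-bad sites of $Q_\ell$. Then (S1) follows from Lemma \ref{mp}(ii), and (S2) from Hypothesis A2.

Let $\ka=\frac12(\ka_j+\ka_{j+1})$, so that $\ka_j-\ka=\ka-\ka_{j+1}\ge1/\log\ell$. The function $\phi(k)=\ka\max(|k|,\ell^{7/8})^{1/2}$ satisfies
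\begin{equation}\label{phi}
|\phi(k)-\phi(k')|\le\min\big(\ka\sqrt{|k-k'|},\ \ell^{-7/16}|k-k'|\big).
\end{equation}
Let $k_*$ maximize $e^{-\phi}|u|$. Comparing with $k=0$, we find $|u(k_*)|\ge1$ and $(\ka-\ka_{j+1})\sqrt{|k_*|}\le\ell^{7/16}$. Thus $|k_*|\le\ell^{7/8}\log^2\ell$. The sequence $\tilde u=u/|u(k_*)|$ satisfies
$$
|\tilde u(k)|\le e^{\phi(k)-\phi(k_*)}\ \text{ for all }k,\qquad|L_\Gamma(\theta)\tilde u|\le\eta_{j+1}\ \text{ on }Q_\ell .
$$
By \eqref{phi} and (S1), $k_*\in\mathcal S$.

Let $\mathcal C$ be the set of the points joined to $k_*$ by a sequence in $\mathcal S$ with steps at most $\ell^\alpha$. By (S2) and \eqref{phi},
\begin{equation}\label{grow}
|\tilde u(k)|\le3e^{\ka\sqrt{|k-k_0|}}\quad\text{for all }k,\text{ whenever }\dist(k_0,\mathcal C)\le\ell^\alpha .
\end{equation}
Consider the shell of the points $k_0\in\Gamma$ with $\frac14\ell^\alpha\le\dist(k_0,\mathcal C)\le\frac34\ell^\alpha$. They are at distance at least $\frac14\ell^\alpha$ from $\mathcal S$. Apply Lemma \ref{mp}(i) at such a point, with the parameters of (S1), and let $k$ be the site it provides. If $|k-k_0|\ge\frac14\ell^\alpha$, then \eqref{grow} gives
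$$
|\tilde u(k_0)|\le3\exp\big(-\ell^{\alpha/2}/(2\log\ell)\big)\le\eta_{j+1}.
$$
If not, then $k\in Q_{\ell/2}\setminus\mathcal S$, so $|\tilde u(k_0)|\le\eta_{j+1}/\eta_j$. Thus $|\tilde u|\le\eta_{j+1}/\eta_j$ on the shell.

Finally let $\mathcal N=\{k:\dist(k,\mathcal C)\le\frac12\ell^\alpha\}$ and $\psi=\mathbf 1_{\mathcal N}\tilde u$. Then $\|\psi\|\ge1$, and $\psi$ is supported in $\Gamma\cap Q_\ell$. The difference $L_\Gamma\psi-\mathbf 1_{\mathcal N}L_\Gamma\tilde u$ is a sum of terms $\pm B_{k-k'}\tilde u(k')$ in which exactly one of $k$ and $k'$ lies in $\mathcal N$. For each term, either $k'$ is in the shell or $|k-k'|\ge\frac14\ell^\alpha$. In the second case $|\tilde u(k')|\le3e^{\frac12\sqrt{|k-k'|}}$ by \eqref{grow}, and we use $|B|_2\le1$. Altogether
$$
\|L_\Gamma(\theta)\psi\|\le C\ell^n\eta_{j+1}/\eta_j\le\eta_{j+1}^{2/3}.
$$
This is \eqref{quasi} at the scale $j+1$, for the box $\Gamma\cap Q_\ell$.
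\end{proof}

\subsection{Measure estimate}

\begin{lemma}\label{measure}
Let $\Oc\subset\D_\gamma$ be compact, and let $V:\Oc\to\V$ satisfy $|B(\om)-B(\om')|_0\le|\om-\om'|$. Consider the $\om\in\Oc$ for which $(\om,V(\om))$ satisfies the initial condition and $\mathrm M_i(1)$ for all $i<j$, but not $\mathrm M_j(2)$. They form a set of measure at most $\eta_j^{1/4}$.
\end{lemma}

\begin{proof}
We drop the index $j$. For a box $\Gamma\subset Q_\ell$, let $E^\Gamma_i(\theta,\om)$, $i\ge1$, be the eigenvalues of $L_\Gamma(\theta)$ in increasing order. They are $1$-Lipschitz in $\theta\in\R$ and $C\ell$-Lipschitz in $\om$. By \eqref{weyl}, for $|\theta|\le CT$ only the first $\ell^C$ of them can be smaller than $1$.

Suppose that $(a_j)$ holds at $\om$ and that $|E_i^\Gamma(\theta,\om)|\le\vartheta/2$. We claim that
\begin{equation}\label{mono}
|E_i^\Gamma(\theta',\om)-E_i^\Gamma(\theta,\om)|\ge\tfrac12|\theta'-\theta|\qquad\text{for }|\theta'-\theta|\le\vartheta/2 .
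\end{equation}
By Rellich's theorem $E_i^\Gamma$ is piecewise analytic in $\theta'$, and its one-sided derivatives are of the form $[u,u]$ with $u$ a unit eigenvector. By $(a_j)$ they have modulus at least $1/2$. Moreover the Krein form does not vanish on the nonzero vectors of the eigenspace, so it is definite there. The two one-sided derivatives at any point therefore have the same sign. This proves \eqref{mono}.

If $\mathrm M_j(2)$ fails at $\om$, there are $\theta$, $k$, $\Gamma'$ and $i'$ with $|E_{i'}^{\Gamma'}(\theta+\om\cdot k,\om)|<2\sqrt\eta$. In addition, either $\theta=0$, or $|E_i^\Gamma(\theta,\om)|<2\sqrt\eta$ for some $\Gamma$ and $i$. Fix all the discrete data, including this alternative, and fix a cube of side $\vartheta\ell^{-5}$ in the variables $(\theta,\om)$. At most $\ell^C\vartheta^{-n-1}=\ell^C\eta^{-1/10}$ such choices are needed.

Let $(\theta,\om)$ and $(\theta',\om')$ correspond to the same choice. By \eqref{mono},
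$$
|\theta-\theta'|+|\theta-\theta'+(\om-\om')\cdot k|\le C\big(\sqrt\eta+\ell|\om-\om'|\big).
$$
Since $|k|\ge\ell^{9/8}$, this forces $|\om-\om'|\le\sqrt\eta$ when $\om-\om'$ is parallel to $k$. By the Fubini theorem, each choice contributes a measure at most $C\sqrt\eta$. The total is at most $C\ell^C\eta^{2/5}\le\eta^{1/4}$.
\end{proof}

\section{Homological equation.}\label{s5}

From now on the constants may depend on $\gamma$ and $\ell_0$. For $0<\varsigma\le1$, the symbol $\Xi(\varsigma)$ denotes a quantity of the form $\exp(C\varsigma^{-5})$, where $C$ may change from line to line. Derivatives in $\ph$ map $\Gc_\s$ to $\Gc_{\s-\varsigma}$ with norm at most $\Xi(\varsigma)$. So does $\partial_\om^{-1}$, on functions of zero mean.

\subsection{The normal equation}

\begin{proposition}\label{inv}
Let $(\om,V)$ be non-resonant and $2\le\s-\varsigma<\s\le4$. Assume that $\|B\|_{\s,\Bc(Y^r)}\le1$ for $0\le r\le s$. For $f\in\Gc_\s(Y^s)$, the equation $L(0)u=f$ has a unique solution in $\Gc_0(Y^1)$, and
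$$
\|u\|_{\s-\varsigma,Y^{s+1}}\le\Xi(\varsigma)\,\|f\|_{\s,Y^s}.
$$
\end{proposition}

\begin{proof}
For $k\in\Z^n$, let $j=j(k)$ be the least integer such that $|k|\le\ell_{j+1}^{5/4}=\ell_j^{15/4}$. For $\theta=0$, the site $k$ is not $j$-singular. If $|k|\le\ell_0^2$, this follows from \eqref{init} and \eqref{sing0}. Otherwise $|k|\ge R_j$, and it follows from $(b_j)$ and $\mathrm M_j(1)$. Note that $\ell_j\le\ell_0+|k|^{4/5}$.

Let $\Gamma$ be a box and $L_\Gamma(0)u=f$ on $\Gamma$, with $\|f\|_{\s,Y^s}\le1$. For every $k$,
\begin{equation}\label{src}
\eta_j^{-1}\max_{k+Q_{\ell_j}}|f|\le C\exp\big(-\s|k|^{1/2}+5|k|^{2/5}\big).
\end{equation}
At a point $k$ where $|u|$ is maximal, $|u(k)|$ is bounded by the left side of \eqref{src}, because $k$ is not singular. Hence $\sup|u|\le C$. In particular $L_\Gamma(0)$ is injective, and so invertible.

Now put $\s_1=\s-\varsigma/2$, and let $k$ maximize $e^{\s_1\sqrt{|k|}}|u(k)|$. We claim that this maximum is at most $\Xi(\varsigma)$. This is clear if $|k|\le C_2\varsigma^{-10}$, where $C_2$ is a large constant. Otherwise let $\tilde u$ be the restriction of $u$ to $k+Q_{|k|/256}$. On this cube $\sqrt{|k|}-\sqrt{|k'|}\le\frac1{16}\sqrt{|k-k'|}$, so
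$$
|\tilde u(k')|\le e^{\frac14\sqrt{|k'-k|}}\,|u(k)|\quad\text{for all }k' .
$$
Outside the cube we use $|u(k')|\le e^{\s_1\sqrt{|k'-k|}}|u(k)|$ and $|B|_\s\le1$. We get, on $k+Q_{\ell_j}$,
$$
|L_\Gamma(0)\tilde u-f|\le\exp\Big(4\sqrt{\ell_j}-\frac\varsigma{32}\sqrt{|k|}\Big)|u(k)|\le\frac{\eta_j}2\,|u(k)| ,
$$
by the choice of $C_2$. Since $k$ is not $j$-singular, $|u(k)|$ is at most twice the quantity \eqref{src}. The claim follows, because $5t^{2/5}-\frac\varsigma2t^{1/2}\le C\varsigma^{-4}$ for $t\ge0$.

Thus $\|u\|_{\s-3\varsigma/4,Y^0}\le\Xi(\varsigma)$. We gain regularity in space by using $s+1$ times the equation $\Lambda u=f-(\om\cdot k)\Sigma u-Bu$ on $\Gamma$. This gives the required bound, uniformly in $\Gamma$. A weak limit as $\Gamma$ exhausts $\Z^n$ is a solution.

Finally, suppose that $u\in\Gc_0(Y^1)$ is a nonzero solution of $L(0)u=0$, and let $|u|$ be maximal at $k$. The restriction of $u$ to a large box shows that $k$ is $j(k)$-singular, which is impossible.
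\end{proof}

By uniqueness, $u$ is real if $f$ is. Suppose that the data depend on $\om$, and that the hypotheses hold in Lipschitz norm. Then
$$
u(\om)-u(\om')=L_\om(0)^{-1}\big[f(\om)-f(\om')-(L_\om(0)-L_{\om'}(0))u(\om')\big],
$$
so the estimate also holds in Lipschitz norm. \emph{From here until the end of Section \ref{limit}, all norms are Lipschitz norms in $\om$ on the set under consideration.}

\subsection{A frame along an approximate torus}\label{frame}
We put $\|K\|_\s^*=\sum\langle k\rangle^2e^{\s\sqrt{|k|}}\|K_k\|_{Z^{s+1}}$. We consider real pairs $(K,\beta)$ such that
\begin{equation}\label{small}
\|K-K_0\|_\s^*+|\beta|+\eps\le\beps,\qquad3\le\s\le4,
\end{equation}
where $\beps$ is small.

The space $\Gc_\s(H^{s+1})$ is a Banach algebra. The Taylor coefficients of $g$ along the unperturbed torus are analytic in $\ph$ in a fixed strip, and satisfy Cauchy estimates. Hence the nonlinear part of $\Fc$ is $\eps$ times a bounded analytic map from a ball around $K_0$ in $\Gc_\s(Z^{s+1})$ to this space. The radius and the bounds do not depend on $\s\le4$.

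We write
$$
e=\Fc(K,\beta),\qquad\Lin=J\partial_\om+\nabla^2H(K),\qquad\Upsilon b=\sum_{a\in\A}b_a(p_a\Psi_a,0),
$$
where $K=(p,q)$. The differential of $\Fc$ is $(\hat K,b)\mapsto\Lin\hat K+\Upsilon b$.

Let $E=\partial_\ph K$ and $E_0=\partial_\ph K_0$, seen as linear maps from $\R^n$ to $Z^{s+1}$. Define
$$
F_0=JE_0\diag(2I_a)^{-1},\qquad F=F_0\big((JE)^\top F_0\big)^{-1},\qquad W=\iota-F(JE)^\top\iota .
$$
The range of $F_0$ is an isotropic subspace of the tangential space, and $(JE_0)^\top F_0=1$. Therefore
\begin{equation}\label{rel}
(JE)^\top F=1,\qquad(JE)^\top W=0,\qquad F^\top JF=0,\qquad W^\top JF=0,\qquad W^\top JW=J .
\end{equation}
The frame $(E,F,W):\R^n\times\R^n\times Y^r\to Z^r$ is $O(\beps)$-close to $(E_0,F_0,\iota)$ in $\Gc_\s$, for $|r|\le s+1$. So this frame and its transpose have bounded inverses in $\Gc_\s$.

By \eqref{rel}, we have $W^\top\Lin(W\zeta)=(J\partial_\om+\Lambda+B)\zeta$, where
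$$
B=W^\top J\partial_\om W+W^\top\nabla^2H(K)W-\Lambda .
$$
This operator is symmetric, because $W^\top JW$ is constant. We put $V_{K,\beta}=\Lambda^{1/2}B\Lambda^{1/2}$.

The difference $W-\iota$ maps $Y^{-s-1}$ to the tangential space. Its norm, and the norm of its derivative in $\ph$, are $O(\beps)$. Hence the terms of $B$ which contain $W-\iota$ map $Y^{-s-1}$ to $Y^{s+1}$. The remaining term gives the multiplication by $v=\eps\,\partial_ug(x,\Lambda_\om^{-1/2}p)$. For small $\beps$ we conclude that
\begin{equation}\label{VK}
V_{K,\beta}\in\V,\qquad\|B\|_{\s,\Bc(Y^r)}\le C\beps\le\eta_0\quad\text{for }|r|\le s .
\end{equation}
Moreover $B$ is a Lipschitz function of $(K,\beta)$ on the set \eqref{small}.

\subsection{Three components of the homological equation}

\begin{proposition}\label{homo}
Assume \eqref{small} on a set $\Oc\subset\D_\gamma$, with $\beps$ small enough, and assume that $(\om,V_{K,\beta})$ is non-resonant for $\om\in\Oc$. For $0<\varsigma\le1$ there are real $\hat K$ and $b$ such that
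$$
\|\hat K\|_{\s-\varsigma}^*+|b|\le\Xi(\varsigma)\|e\|_{\s,Z^s},\qquad
\|e+\Lin\hat K+\Upsilon b\|_{\s-\varsigma,Z^s}\le\Xi(\varsigma)\|e\|_{\s,Z^s}^2 .
$$
\end{proposition}

\begin{proof}
Differentiating the definition of $e$ gives $\Lin E=\partial_\ph e$. Hence, for any $\hat K$,
\begin{equation}\label{green}
E^\top\Lin\hat K=\partial_\om(E^\top J\hat K)+(\partial_\ph e)^\top\hat K .
\end{equation}
The matrix $\Theta=E^\top JE$ is antisymmetric. Its mean is symmetric, by two integrations by parts, and so vanishes. By \eqref{green}, $\partial_\om\Theta=E^\top\partial_\ph e-(\partial_\ph e)^\top E$. Thus $\Theta$ is bounded by $\Xi(\varsigma)\|e\|_{\s,Z^s}$ in $\Gc_{\s-\varsigma/2}$.

Put $f=e+\Upsilon b$. We look for $\hat K=Ex+Fy+W\zeta$, and we require
\begin{align}
\partial_\om y&=E^\top f,\label{h1}\\
L(0)\zeta&=-W^\top\big(f+\Lin(Fy)\big),\label{h2}\\
\partial_\om x&=-F^\top\big(f+\Lin(Fy+W\zeta)\big).\label{h3}
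\end{align}
The function $E^\top f$ is the sum of $\Theta\om$ and of a gradient in $\ph$, so its mean is zero. We solve \eqref{h1} with $y$ of zero mean, and then \eqref{h2} by Proposition \ref{inv}.

The mean of the right side of \eqref{h3} is now an affine function of $b$. To find its linear part, take $f=\Upsilon b$. In this computation we lose a fixed amount of regularity, from $\s=3$ down to $\s=2$, so the constants do not depend on $\varsigma$. We have $y=O(|b|)$ and
$$
\Lin(Fy)=JF\partial_\om y+(\Lin F)y .
$$
The first term is annihilated by $W^\top$ and by $F^\top$. In the second, $\Lin F=O(\beps)$, because $(J\partial_\om+\Lambda_\om)F_0=0$. Also $W^\top\Upsilon=O(\beps)$. Hence $\zeta=O(\beps|b|)$. Up to $O(\beps)$, the linear part is therefore the mean of $-F_0^\top\Upsilon$ at $K=K_0$. This is the mean of $\diag(\cos^2\ph_a)$, namely $\frac12$ times the identity.

So for small $\beps$ there is a unique $b$ for which the mean vanishes, and we then solve \eqref{h3}. This gives the first estimate.

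Let $e'=f+\Lin\hat K$. We use \eqref{rel}, \eqref{green} and the identity $\Lin(Ex)=JE\partial_\om x+(\partial_\ph e)x$. They give
$$
E^\top e'=\partial_\om(\Theta x)+(\partial_\ph e)^\top\hat K,\qquad
F^\top e'=F^\top(\partial_\ph e)x,\qquad W^\top e'=W^\top(\partial_\ph e)x .
$$
Each term is quadratic in $e$. The transposed frame is invertible, so the second estimate follows.
\end{proof}

\section{Proof of the KAM theorem.}\label{s6}

\subsection{The KAM step}
In the situation of Proposition \ref{homo}, put $K^+=K+\hat K$ and $\beta^+=\beta+b$. If this pair satisfies \eqref{small} with $\s-\varsigma$ in place of $\s$, Taylor's formula gives
\begin{equation}\label{step}
\|\Fc(K^+,\beta^+)\|_{\s-\varsigma,Z^s}\le\Xi(\varsigma)\,\|\Fc(K,\beta)\|_{\s,Z^s}^2 .
\end{equation}

\subsection{Choice of parameters}
We first choose $\gamma$ so that $\meas(\D\setminus\D_\gamma)\le\varkappa/4$. Let $\Oc_0$ be the set of the $\om\in\D_\gamma$ which satisfy \eqref{init}. For $k=0$ these inequalities hold when $\ell_0$ is large, since $\lambda_a\ge\sqrt m$. By \eqref{weyl}, the other ones remove a measure at most $\ell_0^C\sqrt{\vartheta_0}$, where $C$ does not depend on $\ell_0$. We fix $\ell_0$ so large that Section \ref{s4} applies, and that this measure and $2\eta_0^{1/4}$ are both at most $\varkappa/4$. We then fix $\beps$ as required in Section \ref{s5}.

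We start from $K_0$ and $\beta_0=0$. The first error satisfies $\|\Fc(K_0,0)\|_{4,Z^s}\le\eps_0:=C\eps$. For $\nu\ge0$ we set
$$
\s_\nu=3+\frac1{\nu+1},\qquad\eps_\nu=\eps_0^{(3/2)^\nu},\qquad t_\nu=1+2^{-\nu},\qquad\Xi_\nu=\exp\big(C(\nu+1)^{10}\big).
$$
Here $\Xi_\nu$ bounds the losses in Proposition \ref{homo} and in \eqref{step} for $\varsigma=\s_\nu-\s_{\nu+1}$. As $\eps\to0$ we have
\begin{equation}\label{eps}
\sup_\nu2^\nu\,\Xi_\nu\,\eps_\nu^{1/2}\to0,\qquad\sum_\nu\Xi_\nu\eps_\nu=O(\eps).
\end{equation}

\subsection{Iterative lemma}

\begin{lemma}\label{iter}
For $\eps$ small enough there are compact sets $\Oc_0\supset\Oc_1\supset\cdots$, and real pairs $(K_\nu,\beta_\nu)$ defined on $\Oc_\nu$, such that for all $\nu\ge0$:
\begin{itemize}
\item[(i)] $(K_\nu,\beta_\nu)$ satisfies \eqref{small} with $\s=\s_\nu$, and $\|\Fc(K_\nu,\beta_\nu)\|_{\s_\nu,Z^s}\le\eps_\nu$;
\item[(ii)] for $\om\in\Oc_{\nu+1}$, the pair $(\om,V_{K_\nu,\beta_\nu})$ satisfies $\mathrm M_j(t_\nu)$ for all $j$;
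\item[(iii)] $\|K_{\nu+1}-K_\nu\|^*_{\s_{\nu+1}}+|\beta_{\nu+1}-\beta_\nu|\le\Xi_\nu\eps_\nu$ on $\Oc_{\nu+1}$;
\item[(iv)] $\meas(\Oc_0\setminus\Oc_1)\le2\eta_0^{1/4}$, and $\meas(\Oc_\nu\setminus\Oc_{\nu+1})\le2\eps_{\nu-1}^{1/4}$ for $\nu\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $(K_\nu,\beta_\nu)$ has been constructed, and let $B_\nu$ be the associated operator. Let $\Oc_{\nu+1}$ be the set of the $\om\in\Oc_\nu$ for which (ii) holds. It is compact, because the failure of $\mathrm M_j(t)$ is an open condition. By \eqref{VK}, the initial condition holds on $\Oc_\nu$. So Proposition \ref{homo} applies on $\Oc_{\nu+1}$, and defines the next pair. It gives (iii). Then \eqref{step} and \eqref{eps} give (i) at the next step.

To prove (iv), we sort the points of $\Oc_\nu\setminus\Oc_{\nu+1}$ according to the first $j$ for which $\mathrm M_j(t_\nu)$ fails. By Lemma \ref{measure}, each $j$ contributes at most $\eta_j^{1/4}$. This settles the case $\nu=0$.

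For $\nu\ge1$, (iii) and \eqref{eps} give $|B_\nu-B_{\nu-1}|_0\le2^{-\nu}\eps_{\nu-1}^{1/2}$. If $\eta_j\ge\eps_{\nu-1}$, the eigenvalues of the operators $L_\Gamma(\theta)$ therefore move by at most $(t_{\nu-1}-t_\nu)\sqrt{\eta_j}$. In that case $\mathrm M_j(t_\nu)$ is inherited from the previous step. The other values of $j$ contribute at most $2\eps_{\nu-1}^{1/4}$.
\end{proof}

\subsection{Passage to the limit}\label{limit}
Let $\Oc=\bigcap\Oc_\nu$. For small $\eps$ we have $\meas(\D\setminus\Oc)\le\varkappa$. On $\Oc$ the pairs $(K_\nu,\beta_\nu)$ converge to a pair $(K,\beta)$ with
$$
\Fc(K,\beta)=0,\qquad\|K-K_0\|_3^*+|\beta|\le C\eps .
$$
This proves Theorem \ref{main}(i). The conditions $\mathrm M_j(1)$ are closed, so $(\om,V_{K,\beta})$ is non-resonant for $\om\in\Oc$.

Fix $\om\in\Oc$, and write a solution of the linearized equation as $Ex+Fy+W\zeta$, where the frame is evaluated at $\ph+t\om$. Now $e=0$ and $\Theta=0$. The computation in the proof of Proposition \ref{homo} gives
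$$
\dot y=0,\qquad J\dot\zeta+(\Lambda+B)\zeta=-W^\top(\Lin F)y,\qquad\dot x=-F^\top\big((\Lin F)y+(\Lin W)\zeta\big).
$$
The last expression is bounded on $\C^n\times Y^r$ for $|r|\le s$, because $F^\top\Lambda_\om\iota=0$. By Proposition \ref{inv} we can solve $L(0)\zeta_0=-W^\top\Lin F$, one column at a time. Replacing $\zeta$ by $\zeta-\zeta_0y$, we are left with the normal equation
\begin{equation}\label{normal}
J\dot\zeta+\big(\Lambda+B(\ph+t\om)\big)\zeta=0 .
\end{equation}
Theorem \ref{main}(ii) therefore follows from the next proposition.

\subsection{Reducibility}

\begin{proposition}\label{red}
Let $(\om,V)$ be non-resonant. There are real numbers $\Omega_b$, signs $\mathsf s_b$ and functions $\phi_b\in C^\infty(\T^n,Y^s)$ such that $e^{i\Omega_bt}\phi_b(\ph+t\om)$ solves \eqref{normal}, and
\begin{equation}\label{orth}
[\phi_b(\ph),\phi_{b'}(\ph)]=\mathsf s_b\,\delta_{bb'}\quad\text{for all }\ph .
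\end{equation}
For $|r|\le s-1$, the map $U(\ph):c\mapsto\sum c_b\phi_b(\ph)$ is an isomorphism from $\ell^2_r$ onto $Y^r$. It is bounded, together with its inverse, uniformly in $\ph$.
\end{proposition}

\begin{proof}
The function $e^{i\theta t}u(\ph+t\om)$ solves \eqref{normal} for all $\ph$ exactly when $L(\theta)u=0$.

\smallskip
\noindent{\bf Step 1: localization.}
Let $\Gamma$ be a box or $\Z^n$, and let $\theta\in\R$. Let $u\ne0$ satisfy $L_\Gamma(\theta)u=0$ and $\|u\|\le2$. Assume that $u$ is \emph{centred}, which means that $|u|$ is maximal at $k=0$. Then the site $0$ is $j$-singular for every $j$. When $\Gamma=\Z^n$, this fact and Lemma \ref{mp}(i) are obtained by restricting $u$ to large boxes.

Suppose that $T_j\ge2|\theta|$. By $(c_j)$ there is no $j$-singular site with $R_j\le|k|\le3R_{j+1}$. So Lemma \ref{mp}(i) gives $|u(k)|\le2e^{-\frac14\sqrt{|k|/2}}$ for $2R_j\le|k|\le2R_{j+1}$. The least admissible $j$ satisfies $R_j\le C\langle\theta\rangle^{7/8}$. Hence this bound holds for all $|k|\ge C\langle\theta\rangle^{7/8}$.

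We deduce that, for some $c>0$ and all integers $|r|\le s$,
\begin{equation}\label{loc}
\|u(k)\|_{Y^s}\le Ce^{-c\sqrt{|k|}}\ \text{ for }|k|\ge C\langle\theta\rangle^{7/8},\qquad\|u\|_{\ell^2(Y^r)}\le C\langle\theta\rangle^r .
\end{equation}
The first bound, and the second one for $r\ge0$, follow by induction on the Sobolev index from $\Lambda u=-(\theta+\om\cdot k)\Sigma u-Bu$. For $r<0$, the same equation and the first bound give
$$
|\theta|\,\|u\|_{\ell^2(Y^r)}\le C\|u\|_{\ell^2(Y^{r+1})}+C\langle\theta\rangle^{7/8}\|u\|_{\ell^2(Y^r)}+O(\langle\theta\rangle^{-\infty}),
$$
and we conclude by downward induction. The constants do not depend on $\Gamma$.

\smallskip
\noindent{\bf Step 2: completeness.}
Let $\Gamma=Q_{\ell_j}$. The operator $\Sigma L_\Gamma(0)$ is a bounded perturbation of a self-adjoint operator whose resolvent belongs to a Schatten class, by \eqref{weyl}. By Keldysh's theorem \cite[Theorem V.10.1]{GK}, such an operator has discrete spectrum and its generalized eigenvectors span a dense subspace.

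Its eigenvectors are the nonzero solutions of $L_\Gamma(\theta)u=0$. By $(a_j)$ they satisfy $|[u,u]|\ge\frac12\|u\|^2$. Hence $\theta$ is real. There is no Jordan block, because $L_\Gamma(\theta)v=\Sigma u$ would give $[u,u]=0$. Distinct eigenspaces are orthogonal for the Krein form. So there is a complete family $(u_i)$ with
$$
L_\Gamma(\theta_i)u_i=0,\qquad[u_i,u_{i'}]=\pm\delta_{ii'},\qquad\|u_i\|^2\le2 .
$$
Let $|u_i|$ be maximal at $k_i$, and put $N_i=|k_i|+\langle\theta_i+\om\cdot k_i\rangle$. Step 1 applies to $u_i(k_i+\cdot)$, with $\theta=\theta_i+\om\cdot k_i$. We claim that
\begin{equation}\label{cnt}
\#\{i:N_i\le N\}\le CN^{n+6}.
\end{equation}
Indeed, let $\Pi$ project onto the modes with $|k|\le CN$ and $\mu_a\le N^2$. Its rank $p$ is $O(N^{n+6})$. If $N_i\le N$, then $\|u_i-\Pi u_i\|\le CN^{-s}$ by \eqref{loc}. For two such indices, $[\Pi u_i,\Pi u_{i'}]=\pm\delta_{ii'}+O(N^{-2s})$. For large $N$, any $p+1$ of the vectors $\Pi u_i$ would thus have an invertible Gram matrix, which is impossible. This proves \eqref{cnt}.

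Let $f$ have finitely many nonzero coordinates $(k,a)$, and let $j$ be large. By \eqref{loc}, used with $r=-s$, we have $|[f,u_i]|\le C_fN_i^{-s}$. Since $s\ge n+8$, the series $\sum_i[u_i,u_i]\,[f,u_i]\,u_i$ converges absolutely. Its difference with $f$ is orthogonal to all the $u_i$ for the Krein form, so its sum is $f$. The terms with $N_i>N$ contribute at most $C_f/N$.

For fixed $N$, the remaining terms are bounded in number, uniformly in $j$. By \eqref{loc} the corresponding pairs $(\theta_i,u_i)$ stay in a compact subset of $\R\times\ell^2(\Z^n,Y^1)$. We let $j\to\infty$ along a subsequence, and then $N\to\infty$. It follows that the spaces
$$
\mathcal E_\theta=\{u\in\ell^2(\Z^n,Y^0):L(\theta)u=0\},\qquad\theta\in\R,
$$
span a dense subspace of $\ell^2(\Z^n,Y^0)=L^2(\T^n,Y^0)$.

\smallskip
\noindent{\bf Step 3: the Floquet basis.}
Let $u\in\mathcal E_\theta$. By Step 1, $(a_j)$ applies to the restriction of $u$ to $Q_{\ell_j}$ for large $j$. Hence $|[u,u]|\ge\frac12\|u\|^2$. So, up to its sign, the Krein form is an equivalent scalar product on $\mathcal E_\theta$. The spaces $\mathcal E_\theta$ are mutually orthogonal for this form. Multiplication by $e^{-ik\cdot\ph}$ maps $\mathcal E_\theta$ onto $\mathcal E_{\theta+\om\cdot k}$.

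Choose one $\theta$ in each class modulo $\om\cdot\Z^n$ for which $\mathcal E_\theta\neq0$, and a basis of $\mathcal E_\theta$ which is orthonormal for this scalar product. Translate each vector of the basis so that it becomes centred. We obtain functions $\phi_b\in\mathcal E_{\Omega_b}$. Since $\om\cdot k\ne0$ for $k\ne0$, the functions $e^{ik\cdot\ph}\phi_b$ are mutually orthogonal for the Krein form. Read in terms of Fourier coefficients, this is \eqref{orth}. These functions are complete by Step 2. The proof of \eqref{cnt} shows that at most $CN^{n+6}$ indices $b$ satisfy $\langle\Omega_b\rangle\le N$.

\smallskip
\noindent{\bf Step 4: bounds on $U$.}
For large $N$, let $U_N(\ph)$ be the restriction of $U(\ph)$ to the indices with $N\le\Omega_b<2N$. The indices with $N\le-\Omega_b<2N$ are treated in the same way. With $\Omega=\diag(\Omega_b)$ we have
\begin{equation}\label{UN}
(\Lambda+B)U_N+J\partial_\om U_N+\Sigma U_N\Omega=0 .
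\end{equation}
Let $a_r=\sup_\ph\|U_N(\ph)\|_{\Bc(\ell^2,Y^r)}$. By \eqref{orth}, $a_0\ge1$.

By \eqref{loc} and the bound on the number of indices, $U_N$ is a trigonometric polynomial of degree $O(N^{7/8})$, up to an error $O(N^{-\infty})$ in $C^1$. By Bernstein's inequality, $\partial_\om U_N$ is bounded in $\Bc(\ell^2,Y^r)$ by $CN^{7/8}a_r+O(N^{-\infty})$. As in Step 1, \eqref{UN} now gives
$$
a_r\le CN^ra_0\quad\text{for all integers }|r|\le s .
$$

To bound $a_0$, let $U^+=\frac12(1+\Sigma)U_N$. By \eqref{UN}, the operator $\Lambda U^++U^+\Omega$ has norm at most $CN^{7/8}a_0$. Since
$$
U^+=\int_0^\infty e^{-t\Lambda}\big(\Lambda U^++U^+\Omega\big)e^{-t\Omega}\,dt,
$$
we get $\|U^+\|\le CN^{-1/8}a_0$. On the other hand, \eqref{orth} gives $U_N^*U_N=2(U^+)^*U^+-\diag(\mathsf s_b)$. Therefore $a_0^2\le1+CN^{-1/4}a_0^2$, and $a_0\le2$.

Using $a_s$ and $a_{-s}$, we see that the part of $U_N$ on the modes $N'\le\langle\mu_a\rangle<2N'$ has norm at most $C\min(N/N',N'/N)^s$. Only finitely many indices $b$ correspond to small $N$. The Schur test over dyadic $N$ and $N'$ then shows that $U(\ph):\ell^2_r\to Y^r$ is uniformly bounded for $|r|\le s-1$.

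By duality, $U^\dagger=\diag(\mathsf s_b)\,U^*\Sigma$ is uniformly bounded from $Y^r$ to $\ell^2_r$. By \eqref{orth}, $U^\dagger U=1$. Multiplication by $UU^\dagger$ is a bounded operator on $L^2(\T^n,Y^0)$ which fixes the complete family $e^{ik\cdot\ph}\phi_b$. So $U(\ph)U^\dagger(\ph)=1$ for almost every $\ph$. By the bound on $a_{-s}$, the matrix elements of $UU^\dagger$ are uniformly convergent series of continuous functions. The identity therefore holds for every $\ph$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
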